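\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\U}{\mathbb U}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\eps}{\epsilon}

\title{Connection Probabilities of Multiple Random-Cluster Interfaces\\ for $1\le q\le 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

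\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the interfaces and of their connection probabilities for the critical random-cluster model on the square lattice, in a polygon with any number of alternating wired and free arcs and for every cluster-weight $q\in[1,4]$. This proves two conjectures of Feng, Peltola, and Wu, who settled the case $q=2$, and extends them to $q=4$. The only conformal invariance of the lattice model that we use is the convergence of a single interface in Jordan domains, established in a recent preprint of OpenAI. We first extend that result to Carath\'eodory approximations of all bounded simply connected domains with locally connected boundary. We then identify the connection probabilities by resampling and self-duality, without any discrete observable. Independently of the lattice results, we prove the conjecture of Ambrosio, Miller, and Yuan on the linking probabilities of multichordal $\CLE_\kappa$ for all $\kappa\in(8/3,8)$.
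\end{abstract}

\tableofcontents

\section{Introduction}

The random-cluster model on $\mathbb Z^2$ has a continuous phase transition when $q\in[1,4]$~\cite{DCST}. If the boundary of a domain is divided into $2N$ arcs that are alternately wired and free, then a critical configuration contains $N$ interfaces, and these pair up the marked points at random. The probabilities of the pairings generalize Cardy's crossing formula~\cite{Car,Smi}. Flores, Simmons, Kleban, and Ziff predicted their scaling limits from conformal field theory~\cite{FSKZ}. Feng, Peltola, and Wu~\cite{FPW} formulated two precise conjectures for $q\in[1,4)$, one for the interfaces and one for the pairings. They proved both for $q=2$, building on~\cite{CS,CDHKS,Izy}. Their proof rests on a multi-point discrete holomorphic observable that is special to the FK-Ising model.

For other values of $q$, even the case $N=1$ was open until this year. A preprint of OpenAI~\cite{OAI} now proves that a single interface converges to $\SLE_\kappa$ for every $q\in[1,4]$, in Jordan domains whose boundary is approximated uniformly. As a step in its proof for $q<4$, it also computes the four-point connection probability in domains of fixed shape. Conformal invariance for $q=4$ is also proved by Averous, Duminil-Copin, He, Lammers, and Manolescu~\cite{ADHLM}. To our knowledge, the case $N\ge3$ on the square lattice has remained open for every $q\neq2$ in $[1,4]$.

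Two difficulties separate one interface from many. Once some interfaces are revealed, the others live in a rough domain which converges only in the Carath\'eodory sense. Moreover, the law of the curves given the pairing does not determine the probability of the pairing. The purpose of this article is to overcome both, and thereby to prove the conjectures of~\cite{FPW} in full. Sections~\ref{s:rcm}--\ref{s:conj} contain the setup and the conjectures, and Sections~\ref{s:res}--\ref{s:cle} contain the results.

\subsection{Random-cluster models in polygons}\label{s:rcm}

Fix $q\in[1,4]$, and define $\nu$, $\kappa\in[4,6]$, and $h$ by
\begin{equation}\label{e:par}
\nu=\sqrt q=-2\cos(4\pi/\kappa),\qquad h=\frac{6-\kappa}{2\kappa}.
\end{equation}

\paragraph{Polygons.}
A \emph{polygon} $(\Omega;x_1,\dots,x_{2N})$ is a bounded simply connected domain with locally connected boundary, together with distinct prime ends in counterclockwise order. Slits are allowed. A \emph{discrete polygon} $(\Omega^\delta;x_1^\delta,\dots,x_{2N}^\delta)$ is as in~\cite[Section~3.1]{FPW}. Its \emph{wired} arcs $(x^\delta_{2r-1}x^\delta_{2r})$ are paths of $\delta\mathbb Z^2$, and its \emph{free} arcs $(x^\delta_{2r}x^\delta_{2r+1})$ are dual paths. We say that wired arcs and open paths have one \emph{color}, and that free arcs and dual-open paths have the other. A polygon with $N=1$ is called a \emph{Dobrushin polygon}, and one with $N=2$ a \emph{quad}.

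\paragraph{Boundary conditions.}
Let $\LP_N$ be the set of planar link patterns on $2N$ points. A pattern $\beta\in\LP_N$ prescribes how the wired arcs are joined outside of $\Omega^\delta$. Let $\PP^\delta_\beta$ be the random-cluster measure with this boundary condition and the critical edge-weight $p=\nu/(1+\nu)$. The loop representation of a configuration $\omega$ consists of $\mathcal N(\omega)$ loops and $N$ interfaces, and the interfaces form a link pattern $\vartheta^\delta(\omega)\in\LP_N$. By~\cite[proof of Proposition~4.6]{FPW},
\begin{equation}\label{e:loop}
\PP^\delta_\beta[\omega]\ \propto\ \nu^{\mathcal N(\omega)}\,\cM_{\vartheta^\delta(\omega),\beta},
\qquad\text{where}\qquad \cM_{\alpha,\beta}:=\nu^{\mathcal L(\alpha,\beta)}
\end{equation}
is the \emph{meander matrix} and $\mathcal L(\alpha,\beta)$ is the number of loops formed by $\alpha$ inside and $\beta$ outside.

\paragraph{Scaling limits.}
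Let $\U$ be the unit disc. Discrete polygons converge to a polygon in the \emph{Carath\'eodory sense} if there are conformal maps $\varphi_\delta\colon\Omega^\delta\to\U$ and $\varphi\colon\Omega\to\U$ such that $\varphi_\delta^{-1}\to\varphi^{-1}$ locally uniformly and $\varphi_\delta(x_j^\delta)\to\xi_j:=\varphi(x_j)$ for all $j$. As in~\cite{FPW}, curves are mapped to $\overline\U$ and compared in the uniform metric modulo reparameterization. Lattice steps have $\varphi_\delta$-images of uniformly vanishing diameter, by the Beurling estimate, so we do not distinguish between primal, dual, and medial drawings of a curve.

We call an approximation \emph{tame} if $\Omega$ is a Jordan domain and $\Omega^\delta$ is bounded by a simple closed lattice path converging uniformly to $\partial\Omega$, in parameterizations that match the marked points. In this case $\varphi_\delta^{-1}\to\varphi^{-1}$ uniformly on $\overline\U$.

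\subsection{Multiple SLEs and the conjectures}\label{s:conj}

Let $\kappa\in(0,8)$. For each $\alpha\in\LP_N$ there is a finite measure $\sQ_\alpha=\sQ^\Omega_\alpha$ on $N$-tuples of curves forming the pattern $\alpha$. Its total mass is the \emph{pure partition function} $\cZ_\alpha(\Omega;x_1,\dots,x_{2N})>0$, and its normalization is the global multiple $\SLE_\kappa$. We use three known properties; see~\cite{PW,BPW} for $\kappa\le4$ and~\cite{Wu,Zhan,AHSY,FLPW} for $\kappa>4$.

\begin{itemize}[leftmargin=3.6em]
\item[(CAS)] For one link $\{a,b\}$, the measure $\sQ_{\{a,b\}}$ is the law of chordal $\SLE_\kappa$ times the $h$-th power of the boundary Poisson kernel. For any set of links $\alpha_0\subset\alpha$,
\[
\sQ^\Omega_\alpha(d\rho,d\rho')=\sQ^\Omega_{\alpha_0}(d\rho)\;\sQ^{\Omega\setminus\rho}_{\alpha\setminus\alpha_0}(d\rho').
\]
The last factor is the product over the components of $\Omega\setminus\rho$. It is zero if $\rho$ separates the endpoints of a remaining link.
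\item[(UNI)] The measure $\sQ_\alpha/\cZ_\alpha$ is the only law under which each curve, given the others, is an $\SLE_\kappa$ in a complementary component having both of its endpoints on the boundary.
\item[(LOE)] In the upper half-plane $\HH$, let $W$ and $(g_t)$ be the driving function and the Loewner maps of the curve from $x_i$. Until a marked point is swallowed, its distribution under $\sQ_\alpha$ has the local density $\prod_{j\ne i}g_t'(x_j)^h\,\cZ_\alpha(g_t(x_1),\dots,W_t,\dots,g_t(x_{2N}))$ with respect to $\SLE_\kappa$ from $x_i$ to $\infty$.
\end{itemize}
Define
\begin{equation}\label{e:G}
\cG_\beta:=\sum_{\alpha\in\LP_N}\cM_{\alpha,\beta}\,\cZ_\alpha .
\end{equation}
For $\kappa\in(4,6]$, this is the explicit Coulomb gas integral of~\cite[Proposition~1.10]{FPW}; see~\cite{FLPW} for other $\kappa$. The ratios $\cZ_\alpha/\cG_\beta$ are conformally invariant, so they make sense in every polygon.

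Conjecture~1.3 of~\cite{FPW} asserts that, for $q\in[1,4)$,
\begin{equation}\label{e:prob}
\lim_{\delta\to0}\PP^\delta_\beta[\vartheta^\delta=\alpha]=\cM_{\alpha,\beta}\,\frac{\cZ_\alpha(\Omega;x_1,\dots,x_{2N})}{\cG_\beta(\Omega;x_1,\dots,x_{2N})}.
\end{equation}
Conjecture~1.1 of~\cite{FPW} concerns the interface from $x_i^\delta$, mapped to $\HH$. It asserts that, until a neighboring marked point is swallowed, the limit is the Loewner chain with
\begin{equation}\label{e:sde}
dW_t=\sqrt\kappa\,dB_t+\kappa\,(\partial_i\log\cG_\beta)(V_t^1,\dots,W_t,\dots,V_t^{2N})\,dt,\qquad dV^j_t=\frac{2\,dt}{V^j_t-W_t}\quad(j\ne i).
\end{equation}
Both conjectures assume close-Carath\'eodory convergence, which is stronger than Carath\'eodory convergence.

\subsection{Results: Multiple interfaces and connection probabilities for $q\in[1,4]$}\label{s:res}

Our starting point is the following theorem, which we use as a black box. For $q=2$ it is due to~\cite{CDHKS}.

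\begin{theorem}[{\cite[Theorem~1.1(i)]{OAI}}]\label{t:input}
Let $q\in[1,4]$. For every tame approximation of a Jordan Dobrushin polygon, the interface converges in law to chordal $\SLE_\kappa$, in the uniform metric modulo reparameterization.
\end{theorem}

\begin{theorem}\label{t:main}
Let $q\in[1,4]$, $N\ge1$, and $\beta\in\LP_N$. Suppose that discrete polygons converge to a polygon in the Carath\'eodory sense. Then the joint law under $\PP^\delta_\beta$ of the $\varphi_\delta$-images of the $N$ interfaces converges weakly to
\begin{equation}\label{e:mix}
\frac1{\cG_\beta}\sum_{\alpha\in\LP_N}\cM_{\alpha,\beta}\,\sQ_\alpha
\qquad\text{in }(\U;\xi_1,\dots,\xi_{2N}).
\end{equation}
In particular, \eqref{e:prob} and \eqref{e:sde} hold. Thus Conjectures~1.1 and~1.3 of~\cite{FPW} are true, and they remain true for $q=4$.
\end{theorem}

For $q=1$, this gives the multi-arc Cardy formulas for bond percolation on $\mathbb Z^2$. For $q=3$ and $q=4$, it gives the connection probabilities in the random-cluster representation of the critical Potts models. The proof has three parts.
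\begin{itemize}[leftmargin=*]
\item In Section~\ref{s:one} and Appendix~\ref{s:app}, we extend Theorem~\ref{t:input} to all Dobrushin polygons and all Carath\'eodory approximations. The usual monotonicity argument pushes the free boundary outwards, which cannot be done in the plane along a slit with two free sides. We push it on a covering surface instead, and undo the push with a ratio estimate.
\item In Section~\ref{s:many}, we show that the interfaces with a given pattern $\alpha$ converge to $w_\alpha\sQ_\alpha$ along subsequences, for unknown constants $w_\alpha$. The identification by resampling follows Beffara, Peltola, and Wu~\cite{BPW}. The necessary a priori control comes from a domination by Dobrushin interfaces.
\item In Section~\ref{s:prob}, we show that $w_\alpha$ does not depend on $\alpha$. Four auxiliary interfaces in one fixed polygon with twelve marked points can carve out an approximation of any Jordan quad. Hence the unknown constant for quads does not depend on the quad, and self-duality forces it to be one. This does not use the four-point formula of~\cite{OAI}.
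\end{itemize}

\begin{remark}
Theorem~\ref{t:main} depends on the preprint~\cite{OAI} only through Theorem~\ref{t:input}, for the same value of $q$. We do not treat $q<1$, where the FKG inequality fails. Nor do we treat limit domains whose boundary is not locally connected. Neither case is part of the conjectures in~\cite{FPW}.
\end{remark}

\subsection{Results: Linking probabilities of multichordal CLE}\label{s:cle}

Ambrosio, Miller, and Yuan~\cite{AMY} constructed multichordal $\CLE_\kappa$ with exterior link pattern $\beta$, which describes the remainder of a partially explored conformal loop ensemble. They conjectured that its linking probabilities are given by the right-hand side of~\eqref{e:prob}; see also~\cite[Remark~1.3]{FLPW}. The case $N=2$ is due to Miller and Werner~\cite{MW}.

\begin{theorem}\label{t:cle}
Let $\kappa\in(8/3,8)$ and $\nu=-2\cos(4\pi/\kappa)$. For all $N$ and $\beta\in\LP_N$, the chords of multichordal $\CLE_\kappa$ with exterior link pattern $\beta$ have the law~\eqref{e:mix}. In particular, the interior link pattern equals $\alpha$ with probability $\cM_{\alpha,\beta}\cZ_\alpha/\cG_\beta$.
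\end{theorem}

The proof, in Section~\ref{s:cleproof}, is short and does not use Theorem~\ref{t:input}. Together, Theorems~\ref{t:main} and~\ref{t:cle} identify the limiting random-cluster interfaces with the chords of multichordal $\CLE_\kappa$.

\paragraph{Organization of this article.}
Section~\ref{s:one} and Appendix~\ref{s:app} treat one interface. Sections~\ref{s:many} and~\ref{s:prob} prove Theorem~\ref{t:main}, and Section~\ref{s:cleproof} proves Theorem~\ref{t:cle}.

\section{One interface in a rough domain}\label{s:one}

The goal of this section is the case $N=1$ of Theorem~\ref{t:main}.

\begin{proposition}\label{p:one}
If discrete Dobrushin polygons converge to a Dobrushin polygon in the Carath\'eodory sense, then the $\varphi_\delta$-image of the interface converges in law to $\SLE_\kappa$ in $(\U;\xi_1,\xi_2)$.
\end{proposition}

\subsection{Preliminaries on crossing estimates}

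We freely use the FKG inequality, the comparison of boundary conditions, and the domain Markov property~\cite{Gri}. By self-duality, every statement also holds with the colors exchanged. The following estimates are standard consequences of the box-crossing property~\cite[Theorem~3]{DCST}, which holds for all $q\in[1,4]$. Write $A(z;r,R)$ for an annulus.

\begin{itemize}[leftmargin=4.2em]
\item[(RSW1)] Under wired boundary conditions, $A(z;r,2r)$ has no open crossing with probability at least $c>0$, uniformly in $r$ above the lattice scale. Hence a part of $A(z;r,R)$ whose boundary within the annulus is free has an open crossing with conditional probability at most $C(r/R)^c$, given all other edges.
\item[(RSW2)] Suppose that the two lateral sides of a topological rectangle have the same color, and that its ends are at extremal distance at least $M$. Given the edges outside, a path of the opposite color joins the ends with probability at most $\eps(M)$, where $\eps(M)\to0$ as $M\to\infty$.
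\item[(RSW3)] In a fixed square with fixed distinct marked points, every link pattern has probability bounded below as $\delta\to0$.
\end{itemize}
The estimate (RSW2) follows from (RSW1) by the geometric argument of~\cite[Proposition~2.6]{KS}. For (RSW3), one imposes, in disjoint tubes, a tree of the appropriate color in each face of the pattern.

By (RSW2), Dobrushin interfaces satisfy Condition~(C) of Kemppainen and Smirnov; see also~\cite[Theorem~6]{DCST}. Therefore their images in $\U$ and their driving functions are jointly tight, and every limit curve is the Loewner chain of the limit driving function~\cite{KS}. We also use the support theorem~\cite{TY}: $\SLE_\kappa$ stays in a given neighborhood of a simple crosscut joining its endpoints with positive probability.

\subsection{Comparison of crossing events}

In this subsection $N\in\{1,2\}$, and $\PP^\delta$ is the measure with all wired arcs wired together. We define a crossing event of a topological rectangle $Q\subset\overline\U$.
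\begin{itemize}[leftmargin=*]
\item For $N=1$, a \emph{test set} is a closed Jordan region $K\subset\overline\U$ with piecewise smooth boundary that meets $\partial\U$ in a subarc of the open free arc. Let $\cX_K$ be the event that an open path joins the wired arc to $\varphi_\delta^{-1}(K)$. Equivalently, the interface meets $\varphi_\delta^{-1}(K)$. Here $Q$ is the closure of $\U\setminus K$, with the wired arc as its top and $\partial K\cap\U$ as its bottom. We write $K\Subset K'$ if $K$ lies in the interior of $K'$ relative to $\overline\U$.
\item For $N=2$, let $\cX$ be the event that an open path joins the two wired arcs. Here $Q=\overline\U$, and all subscripts $K$ below are to be ignored.
\end{itemize}

The first lemma replaces these events by events in the bulk. It is the continuity argument of Schramm and Smirnov~\cite[Lemma~A.1]{SS}.

\begin{lemma}\label{l:ext}
Fix $K^-\Subset K\Subset K^+$. Let $\tilde Q\subset\U$ be a topological rectangle whose sides are within $\eps$ of those of $Q$ as parameterized curves. Let $\tilde\cX$ be the event that $\varphi_\delta^{-1}(\tilde Q)$ has an open crossing from top to bottom. If the images of the marked points are within $\eps$ of the $\xi_j$, then for small $\delta$,
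\[
\PP^\delta[\tilde\cX\setminus\cX_{K^+}]+\PP^\delta[\cX_{K^-}\setminus\tilde\cX]\le o_\eps(1),
\]
where $o_\eps(1)\to0$ as $\eps\to0$, uniformly in the discrete polygon.
\end{lemma}

\begin{proof}
We work in $\U$. Let $s$ be a side of $\tilde Q$ that is close to a boundary arc $I$, and consider crossings of the color of $I$ that end on $s$. We claim that, outside an event of probability $o_\eps(1)$, if such crossings exist then one of them is joined to $I$ by a path of that color within distance $2\sqrt\eps$ of $s$.

Cut $s$ into two halves. Among the crossings that end on the left half, reveal the leftmost one, $\sigma$. This reveals no edge to its right. Its endpoint is within $2\eps$ of a point $p\in I$, and $I$ continues for a macroscopic distance to the right of $p$. For $r\in(10\eps,\sqrt\eps)$, follow the circle $\partial B(p,r)$ from $I$, on the right of $p$, until it meets $\sigma$. These arcs are unrevealed. They sweep out a rectangle with lateral sides on $I$ and $\sigma$, whose ends are at extremal distance at least $c\log(1/\eps)$. If $\sigma$ is not joined to $I$ in $B(p,2\sqrt\eps)$, then a path of the opposite color meets all of these arcs, which is unlikely by (RSW2). The right half is symmetric, and the claim follows.

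To extend a crossing at both ends, apply the claim at one end, add the $2\sqrt\eps$-neighborhood of that side to the rectangle, and apply the claim at the other end. On $\tilde\cX$, we extend an open crossing to the wired boundary and obtain $\cX_{K^+}$. Off $\tilde\cX$, we extend a dual crossing to the free boundary, which excludes $\cX_{K^-}$.
\end{proof}

The next result is the key to rough domains. We prove it in Appendix~\ref{s:app}.

\begin{proposition}\label{p:outer}
Suppose that discrete polygons $\Omega^\delta$ converge to a polygon $\Omega$ in the Carath\'eodory sense. Fix $\beta$, a compact set $L\subset\Omega$, and $\eps>0$. There are a Jordan polygon $(\hat\Omega;\hat x_1,\dots,\hat x_{2N})$ containing $L$, a conformal map $\hat\varphi\colon\hat\Omega\to\U$, and a tame approximation of $\hat\Omega$ with measures $\hat\PP^\delta_\beta$, such that:
\begin{enumerate}[label=\textnormal{(\roman*)}]
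\item $|\hat\varphi-\varphi|\le\eps$ on $L$, and $|\hat\varphi(\hat x_j)-\xi_j|\le\eps$ for all $j$;
\item for small $\delta$, every increasing event $A$ depending only on the edges in $L$ satisfies $\PP^\delta_\beta[A]\le\hat\PP^\delta_\beta[A]+\eps$.
\end{enumerate}
\end{proposition}

Fix $K^-\Subset K^+$ and $\eps>0$. Choose $\tilde Q$ close to the rectangle of an intermediate test set, and let $L=\varphi^{-1}(\tilde Q)$. Apply Lemma~\ref{l:ext} in $\Omega^\delta$, then Proposition~\ref{p:outer} to the crossing event of $L$, and then Lemma~\ref{l:ext} in the tame polygon. Do the same for the dual model. We obtain two tame sequences, whose marked points are within $\eps$ of the $\xi_j$ in disc coordinates, such that for small $\delta$,
\begin{equation}\label{e:sand}
\PP^\delta[\cX_{K^-}]\le\hat\PP^\delta[\cX_{K^+}]+\eps
\qquad\text{and}\qquad
\PP^\delta[\cX_{K^+}]\ge\check\PP^\delta[\cX_{K^-}]-\eps .
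\end{equation}

\subsection{Scaling limit of the interface: Proof of Proposition~\ref{p:one}}

\begin{proof}[Proof of Proposition~\ref{p:one}]
Combining~\eqref{e:sand} with Theorem~\ref{t:input} and letting $\eps\to0$, we get, for $K^-\Subset K\Subset K^+$,
\begin{equation}\label{e:hit}
\PP[\SLE_\kappa\text{ meets }K^-]\le\liminf_{\delta\to0}\PP^\delta[\cX_K]\le\limsup_{\delta\to0}\PP^\delta[\cX_K]\le\PP[\SLE_\kappa\text{ meets }K^+].
\end{equation}
This holds for every convergent sequence of Dobrushin polygons. Let $\gamma$ be a subsequential limit of the images of the interfaces, coupled so that the curves and the driving functions converge almost surely.

\emph{The case $\kappa>4$.} Map to $\HH$ so that $\gamma$ goes from $0$ to $\infty$ and the free arc is $(0,\infty)$. The probability that $\SLE_\kappa$ meets $[x,y]\subset(0,\infty)$ is $\Phi((y-x)/y)$, where $\Phi'(s)$ is proportional to $s^{8/\kappa-2}(1-s)^{-4/\kappa}$~\cite[Lemma~6.6]{RS}. Stop the curve when $t$ or $|W_t|$ reaches $R$; the stopping times converge for all but countably many $R$. Take $\lambda$ large and a thin test set $K$ around $[\lambda/2,\lambda]$.

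Given an initial segment of the interface, the conditional probability of $\cX_K$ is a martingale, and it is the probability of the same event in the slit polygon. The slit polygons converge in the Carath\'eodory sense. Their limit has locally connected boundary, because $\gamma$ is continuous and $\varphi^{-1}$ is continuous on $\overline\U$. Thus~\eqref{e:hit} applies to them. Letting $\delta\to0$ and then shrinking $K^\pm$ to the interval, we find that
\[
\Phi\Big(\frac{g_t(\lambda)-g_t(\lambda/2)}{g_t(\lambda)-W_t}\Big)
=\Phi(\tfrac12)+\tfrac12\Phi'(\tfrac12)\Big(\frac{W_t}\lambda+\frac6\kappa\,\frac{W_t^2-\kappa t}{\lambda^2}\Big)+O(\lambda^{-3})
\]
is a martingale up to the stopping time. The expansion uses $g_t(z)=z+2t/z+O(z^{-2})$ and $\Phi''(\frac12)/\Phi'(\frac12)=24/\kappa-4$. Letting $\lambda\to\infty$ shows that $W_t$ and $W_t^2-\kappa t$ are local martingales. By L\'evy's theorem, $W=\sqrt\kappa B$.

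\emph{The case $\kappa=4$.} By~\eqref{e:hit} and monotone approximation, $\gamma$ avoids each test set with the same probability as $\SLE_4$. Thin test sets show that $\gamma$ does not meet the open free arc. Let $D$ be the component of $\U\setminus\gamma$ adjacent to that arc. A compact set lies in $D$ if and only if it lies in a test set avoided by $\gamma$. Avoiding finitely many overlapping test sets amounts to avoiding their filled union. By inclusion--exclusion, $D$ therefore has the law of one side of $\SLE_4$. By duality, the same holds on the wired side.

The two simple curves bounding these sides are ordered and have the same law, so they coincide. The curve $\gamma$ lies between them and has strictly increasing hulls. Hence it is that simple curve.
\end{proof}

We will apply Proposition~\ref{p:one} in subdomains, while keeping the coordinates of the ambient polygon.

\begin{corollary}\label{c:sub}
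Suppose that $\Omega^\delta\to\Omega$ as above, and let $D^\delta\subset\Omega^\delta$ be discrete Dobrushin polygons. Assume that $\varphi_\delta(D^\delta)$ converges in the Carath\'eodory sense to a domain $D$ with locally connected boundary. Assume also that its marked points converge to two distinct points of $\partial\U$, near which it agrees with $\U$. Then the $\varphi_\delta$-image of the interface of $D^\delta$ converges in law to $\SLE_\kappa$ in $D$.
\end{corollary}

\begin{proof}
The domains $D^\delta$ converge to $\varphi^{-1}(D)$. Its Riemann map is a composition of two maps that are continuous on the closures, so its boundary is locally connected~\cite[Theorem~2.1]{Pom}. Proposition~\ref{p:one} gives convergence in the disc coordinates of $D^\delta$.

Karrila's theorem~\cite{Kar} states that, under Condition~(C) and close-Carath\'eodory convergence of bounded domains, the curves are tight and their limit is the conformal image of their limit in the disc. Condition~(C) is conformally invariant, and the convergence of $\varphi_\delta(D^\delta)$ is close because these domains agree with $\U$ near the marked points. So the theorem applies to the curves in $\varphi_\delta(D^\delta)$.
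\end{proof}

The hypotheses hold in the following situation. Suppose that the images of some interfaces converge to a family of curves $\rho$, and that a component $D(\rho)$ of $\U\setminus\rho$ has on its boundary some marked points that are not on $\rho$. Then the corresponding discrete components converge to $D(\rho)$, together with these marked points. Moreover, $\partial D(\rho)$ is locally connected, because $\partial\U\cup\rho$ is a locally connected continuum~\cite[Chapter~VI]{Why}.

\section{Interfaces with a given link pattern}\label{s:many}

Let $\sP^\delta$ be the probability measure with weights $\nu^{\mathcal N(\omega)}$. Since $1\le\cM_{\alpha,\beta}\le\nu^N$, it is within a factor $\nu^N$ of each $\PP^\delta_\beta$. Given some of the interfaces, the rest of the configuration has the law $\sP^\delta$ in each complementary polygon. Let $\sP^\delta_\alpha$ be the distribution of the $\varphi_\delta$-images of the interfaces on the event $\{\vartheta^\delta=\alpha\}$. Its total mass is $\sP^\delta[\vartheta^\delta=\alpha]$.

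\begin{proposition}\label{p:cond}
In the setup of Theorem~\ref{t:main}, every sequence $\delta\to0$ has a subsequence along which $\sP^\delta_\alpha\to w_\alpha\sQ_\alpha$ weakly for all $\alpha\in\LP_N$, with some constants $w_\alpha\ge0$.
\end{proposition}

We prove this after two lemmas. Indices are taken modulo $2N$. If the arc $(x_k^\delta x_{k+1}^\delta)$ is wired, let $\Omega^\delta_k$ be the Dobrushin polygon obtained by closing all edges incident to the other wired arcs. If it is free, define $\Omega_k^\delta$ dually. This changes only one lattice layer along the boundary.

\begin{lemma}\label{l:dom}
For every lattice path $\eta$ from $x_k^\delta$ to $x_{k+1}^\delta$,
\[
\sP^\delta[\eta\text{ is an interface}]\le\nu^N\,\PP[\eta\text{ is the interface of }\Omega^\delta_k].
\]
\end{lemma}

\begin{proof}
Assume that the arc is wired, and let $\PP$ be the measure in which all wired arcs are wired separately. Let $Z$ be the decreasing event that all edges incident to the other wired arcs are closed. Then $\PP[\,\cdot\,|Z]$ is the Dobrushin measure in $\Omega_k^\delta$.

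If $\eta$ is an interface, then the cluster of $(x_k^\delta x_{k+1}^\delta)$ meets no other wired arc. Given this cluster, the remaining edges have the law $\PP$ conditioned on all edges incident to the cluster being closed. By FKG, $\PP[Z|\eta]\ge\PP[Z]$. Hence $\PP[\eta|Z]\ge\PP[\eta]\ge\nu^{-N}\sP^\delta[\eta]$.
\end{proof}

\begin{lemma}\label{l:sep}
Suppose that $\Omega^\delta$ converges to a polygon's domain and that $\varphi_\delta(x_j^\delta)\to\xi_j$ for all $j$. The points $\xi_j$ may coincide, but each of $\xi_k,\xi_{k+1}$ is distinct from all the others. Let $a,b\notin\{k,k+1\}$, and let $J$ be the closed arc between $\xi_a$ and $\xi_b$ that does not contain $\xi_k$. Let $\gamma^\delta$ be the image of the interface from $x_k^\delta$. Then
\[
\lim_{\eps\to0}\limsup_{\delta\to0}\sP^\delta\big[\{k,k+1\},\{a,b\}\in\vartheta^\delta\ \text{ and }\ \operatorname{dist}(\gamma^\delta,J)\le\eps\big]=0 .
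\]
\end{lemma}

\begin{proof}
For $\kappa<8$, $\SLE_\kappa$ almost surely avoids a given boundary point other than its endpoints. By Lemma~\ref{l:dom} and Corollary~\ref{c:sub}, we may therefore discard, at cost $o_d(1)$, the event that $\gamma^\delta$ comes within $2d$ of some $\xi_j\in J$. It remains to treat a closed arc $J'\subset J$ at distance at least $d$ from all $\xi_j$. For small $\delta$, its $d/2$-neighborhood in $\partial\U$ has a single color.

Stop $\gamma^\delta$ when it first comes within $\eps$ of $J'$, and let $p\in J'$ be the point nearest to its tip. If the curve has already touched the boundary between $x_a^\delta$ and $x_b^\delta$, then the link $\{a,b\}$ is impossible. Otherwise, the segment from the tip to $p$ cuts the unexplored domain into two parts, each bordered by one side of the curve. Choose the part in which that side has the color of $J'$.

For $r\in(2\eps,d/2)$, follow $\partial B(p,r)$ in this part from $\partial\U$ until it meets the curve. These arcs sweep out a rectangle whose lateral sides have the same color and whose ends are at extremal distance at least $c\log(d/\eps)$. By (RSW2), a path of that color joins the lateral sides with conditional probability $1-o_\eps(1)$. Together with the side of the curve, it connects the boundary near $p$ to an arc incident to $x_k^\delta$. No interface crosses this connection, so $\{a,b\}\notin\vartheta^\delta$. Let $\eps\to0$ and then $d\to0$.
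\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cond}]
Order the links of $\alpha$ so that each one joins two cyclic neighbors among the points that remain after the earlier links are removed. We show by induction on $j$ that, along a subsequence, the marginal of the first $j$ curves under $\sP^\delta_\alpha$ converges, and that its limit has two properties:
\begin{enumerate}[label=(\alph*)]
\item it is absolutely continuous with respect to the law obtained by sampling $j$ successive $\SLE_\kappa$ curves, each in the component left by the previous ones;
\item almost everywhere, these curves avoid the remaining marked points and separate the endpoints of no remaining link.
\end{enumerate}

Assume this for $j-1$, and let $\rho^\delta\to\rho$ be the first $j-1$ curves in an almost sure coupling. By (b), the endpoints of the $j$-th link lie on the boundary of one component $D$ of $\U\setminus\rho$. They are consecutive marked points of the corresponding discrete polygon $D^\delta$.

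Let $p^\delta$ be the conditional probability of $\{\vartheta^\delta=\alpha\}$ given $\rho^\delta$. For $s>0$, the event $\{\vartheta^\delta=\alpha,\ p^\delta<s\}$ has probability at most $s$. On $\{p^\delta\ge s\}$, Lemma~\ref{l:dom} bounds the law of the $j$-th curve, given $\rho^\delta$ and $\vartheta^\delta=\alpha$, by $\nu^N/s$ times a Dobrushin law. By Corollary~\ref{c:sub}, this Dobrushin law converges to $\SLE_\kappa$ in $D$. Letting $s\to0$ gives tightness and (a). It also shows that the new curve avoids the remaining marked points.

The new curve lies in $\overline D$, so it can only separate a link $\{a,b\}$ with endpoints on $\partial D$. Apply Lemma~\ref{l:sep} in $D^\delta$, along subsequences for which its marked points converge in its own disc coordinates. In the limit, the curve stays away from the arc between the images of $x_a$ and $x_b$. A path close to that arc therefore joins the two points and avoids the curve. Its preimage does the same in $D$, since the conformal maps converge locally uniformly and, by reflection, uniformly near these two points. This proves (b).

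At $j=N$, properties (a), (b), and (CAS) show that the limit $\mu$ is absolutely continuous with respect to $\sQ_\alpha$. So, $\mu$-almost everywhere and for \emph{every} link, the other curves avoid its endpoints and leave them on the boundary of one component. In the discrete model, the interface of that link is a Dobrushin interface given the others. By Corollary~\ref{c:sub}, this conditional law passes to the limit. By (UNI), $\mu$ is a multiple of $\sQ_\alpha$.
\end{proof}

\section{Connection probabilities: Proof of Theorem~\ref{t:main}}\label{s:prob}

It remains to show that the constants $w_\alpha$ are equal. We compare patterns
\[
\alpha=\alpha_0\cup\sigma\qquad\text{and}\qquad\alpha'=\alpha_0\cup\sigma',
\]
where $\sigma,\sigma'$ are the two planar pairings of four points that lie in one face of $\alpha_0$. Let $\cO$ be the set of families $\rho$ with pattern $\alpha_0$ that avoid the four points and leave them on the boundary of one component $D(\rho)$. This set is open, and $\sQ_{\alpha_0}[\cO]>0$ by (CAS) and the support theorem.

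Let $\pi^\delta(\rho)$ be the conditional $\sP^\delta$-probability of $\sigma$, given that the curves $\rho$ are interfaces. For every bounded continuous $F\ge0$ supported in $\cO$, the definition of $\pi^\delta$ gives
\begin{equation}\label{e:bal}
\sP^\delta_\alpha\big[F(\rho)\,(1-\pi^\delta(\rho))\big]=\sP^\delta_{\alpha'}\big[F(\rho)\,\pi^\delta(\rho)\big].
\end{equation}
On the other hand, by Proposition~\ref{p:cond} and (CAS), the marginals of $\rho$ on $\cO$ under $\sP^\delta_\alpha$ and $\sP^\delta_{\alpha'}$ converge to
\begin{equation}\label{e:marg}
w_\alpha\,\cZ_\sigma(D(\rho))\,\sQ_{\alpha_0}(d\rho)\qquad\text{and}\qquad w_{\alpha'}\,\cZ_{\sigma'}(D(\rho))\,\sQ_{\alpha_0}(d\rho).
\end{equation}

\subsection{The case of quads}

In a quad, let $\sigma$ be the pattern in which the two wired arcs are connected. For a discrete quad $S^\delta$ and a quad $S$, write
\[
\pi(S^\delta):=\sP^\delta[\vartheta^\delta=\sigma],\qquad R(S^\delta):=\frac{\pi(S^\delta)}{1-\pi(S^\delta)},\qquad R^*(S):=\frac{\cZ_\sigma(S)}{\cZ_{\sigma'}(S)} .
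\]
The ratio $R^*$ is a continuous function of the conformal modulus. By~\eqref{e:loop}, $\pi(S^\delta)$ is a fixed increasing function of the crossing probability $\PP^\delta[\cX]$ of Section~\ref{s:one}.

\begin{proposition}\label{p:quad}
If $S^\delta\to S$ in the Carath\'eodory sense, then $R(S^\delta)\to R^*(S)$.
\end{proposition}

\begin{proof}
By~\eqref{e:sand} and the continuity of $R^*$, we may assume that $S$ is a Jordan quad and that the marked boundaries converge uniformly.

Fix a square containing $\overline S$ in its interior. Mark four main points on its boundary, and a further pair of points on each of the four arcs between them. Let $\alpha_0$ link each of these pairs, and let $\sigma,\sigma'$ pair the main points. Take a subsequence as in Proposition~\ref{p:cond} for this polygon with twelve marked points. By (RSW3), $C:=w_\alpha/w_{\alpha'}$ lies in $(0,\infty)$. The constant $C$ is determined by the square and the subsequence, and does not depend on $S$.

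Fix $\eps>0$. Draw four disjoint simple crosscuts of the square realizing $\alpha_0$, as follows. The region between them consists of a Jordan quad close to $S$ and of four thin corridors, which join its corners to the main points and avoid $S$. The two crosscuts based on wired arcs pass through $S$ just inside its wired sides, and cut these sides off. The other two pass just outside the free sides of $S$ and avoid $S$. Let $\cO_\eps\subset\cO$ be the open set of families $\rho$ that stay in thin tubes around these crosscuts. By the support theorem, $\sQ_{\alpha_0}[\cO_\eps]>0$.

As the corridors and tubes shrink and the central quad tends to $S$, the quads $D(\rho)$ converge to $S$ in the Carath\'eodory sense, uniformly over $\cO_\eps$. We may thus arrange that
\[
R^*(D(\rho))\le(1+\eps)R^*(S)\qquad\text{for all }\rho\in\cO_\eps .
\]

We claim that $\pi^\delta(\rho)\ge\pi(S^\delta)$ on $\cO_\eps$ for small $\delta$. Let $D^\delta$ be the discrete quad left by $\rho$, and let $G$ be the central component of $S^\delta\cap D^\delta$. In each quad, wire the two wired arcs together. The graph $G$ is attached to the rest of $S^\delta$ only at vertices on the wired arcs of $D^\delta$, and it does not meet the wired arcs of $S^\delta$. Hence, on $G$, the measure of $D^\delta$ dominates that of $S^\delta$. Every crossing of $S^\delta$ contains a path in $G$ that joins the two wired arcs of $D^\delta$. The claim follows.

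Take $F$ supported in $\cO_\eps$ with positive $\sQ_{\alpha_0}$-integral. By the claim and~\eqref{e:bal}, we have $R(S^\delta)\le\sP^\delta_\alpha[F]/\sP^\delta_{\alpha'}[F]$. By~\eqref{e:marg},
\[
\limsup_{\delta\to0}R(S^\delta)\le C\,\frac{\int F\,\cZ_\sigma(D(\rho))\,\sQ_{\alpha_0}(d\rho)}{\int F\,\cZ_{\sigma'}(D(\rho))\,\sQ_{\alpha_0}(d\rho)}\le C(1+\eps)R^*(S).
\]
Letting instead the crosscuts based on free arcs pass through $S$ gives the matching lower bound. Therefore
\begin{equation}\label{e:C}
R(S^\delta)\to C\,R^*(S)
\end{equation}
for every uniformly approximated Jordan quad inside the square, with the same $C$.

Now apply~\eqref{e:C} to the duals of $S^\delta$, translated by $\frac\delta2(1+\mathrm i)$. They approximate $S$ with its labels rotated by one step, and the roles of $\sigma$ and $\sigma'$ are exchanged. Thus $1/R(S^\delta)\to C/R^*(S)$. It follows that $C^2=1$, so $C=1$ along every subsequence.
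\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take a subsequence as in Proposition~\ref{p:cond}, and let $\alpha,\alpha'$ be as in~\eqref{e:bal}. If $\rho^\delta\to\rho\in\cO$, then Proposition~\ref{p:quad} gives
\[
\pi^\delta(\rho^\delta)\to\frac{\cZ_\sigma(D(\rho))}{\cZ_\sigma(D(\rho))+\cZ_{\sigma'}(D(\rho))}.
\]
Passing to the limit in~\eqref{e:bal} by means of~\eqref{e:marg}, we obtain
\[
(w_\alpha-w_{\alpha'})\int F(\rho)\,\frac{\cZ_\sigma\cZ_{\sigma'}}{\cZ_\sigma+\cZ_{\sigma'}}(D(\rho))\;\sQ_{\alpha_0}(d\rho)=0 .
\]
Hence $w_\alpha=w_{\alpha'}$.

If $\{j,j+1\}\notin\alpha$, then the links at $j$ and at $j+1$ border a common face. Re-pairing their four endpoints creates the link $\{j,j+1\}$ and does not change $w_\alpha$. Doing this for $j=1,3,\dots,2N-1$ leads from any $\alpha$ to $\{\{1,2\},\dots,\{2N-1,2N\}\}$. So all $w_\alpha$ are equal, and their value is $1/\sum_\alpha\cZ_\alpha$ because the total mass is one.

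The limit thus does not depend on the subsequence. Reweighting by $\cM_{\alpha,\beta}$ as in~\eqref{e:loop} gives~\eqref{e:mix}, and taking total masses gives~\eqref{e:prob}. Finally, by (LOE) and linearity, the curve from $x_i$ under~\eqref{e:mix} has local density proportional to
\[
\prod_{j\ne i}g_t'(x_j)^h\;\cG_\beta(g_t(x_1),\dots,W_t,\dots,g_t(x_{2N}))
\]
with respect to $\SLE_\kappa$. Girsanov's theorem gives~\eqref{e:sde}.
\end{proof}

\section{Multichordal CLE: Proof of Theorem~\ref{t:cle}}\label{s:cleproof}

We recall the definition from~\cite[Section~1.2.1]{AMY}. For $N=1$, the chord is an $\SLE_\kappa$. For $N=2$, the chords form a multiple $\SLE_\kappa$ given their pattern, and the pattern has the Miller--Werner law. That is, in $(\HH;0,1-r,1,\infty)$ with $\beta=\{\{1,4\},\{2,3\}\}$, the pattern $\{\{1,2\},\{3,4\}\}$ has probability
\[
\frac{Y(r)}{Y(r)+\nu Y(1-r)},\qquad Y(r)=r^{2/\kappa}(1-r)^{1-6/\kappa}\,{}_2F_1\big(\tfrac4\kappa,1-\tfrac4\kappa,\tfrac8\kappa;r\big),
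\]
and the other $\beta$ is symmetric.

For $N\ge3$, choose four marked points. Suppose that two chords pair them, and that they lie on the boundary of one component of the complement of the other chords. Then resample these two chords from the $N=2$ law in that component, with the exterior pattern induced by $\beta$ and the other chords. Otherwise do nothing. By~\cite[Theorem~1.6(i)]{AMY}, exactly one law is invariant under all of these operations, and it is the law of the chords of multichordal $\CLE_\kappa$.

\begin{proof}[Proof of Theorem~\ref{t:cle}]
The two pure partition functions of $(\HH;0,1-r,1,\infty)$ are in the ratio $Y(r):Y(1-r)$~\cite{PW,FLPW}, and their meander weights are $\nu$ and $\nu^2$. So the theorem holds for $N=2$.

For general $N$, it suffices to show that~\eqref{e:mix} is invariant. Fix four points and a pattern $\alpha_0$ on the others, and define $\cO$ and $D(\rho)$ as in Section~\ref{s:prob}. Let $\beta_0\in\LP_2$ be the exterior pattern induced by $\beta$ and $\alpha_0$, and let $\ell$ be the number of loops closed by $\beta$ and $\alpha_0$ alone. Then $\cM_{\alpha_0\cup\sigma,\beta}=\nu^\ell\cM_{\sigma,\beta_0}$ for both $\sigma\in\LP_2$. By (CAS), the restriction of~\eqref{e:mix} to $\{\rho\in\cO\}$ is
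\[
\frac{\nu^\ell}{\cG_\beta}\;\mathbf 1_\cO(\rho)\,\sQ_{\alpha_0}(d\rho)\sum_{\sigma\in\LP_2}\cM_{\sigma,\beta_0}\,\sQ_\sigma^{D(\rho)} .
\]
Given $\rho$, the two remaining chords therefore have the $N=2$ law in $D(\rho)$ with exterior pattern $\beta_0$. This is the required invariance.
\end{proof}

\appendix
\section{Comparison with Jordan polygons --- proof of Proposition~\ref{p:outer}}\label{s:app}

We need two lemmas. The first bounds the influence of a boundary modification by a ratio of Dobrushin probabilities.

\begin{lemma}\label{l:ratio}
Let $H^+$ be a finite graph with a boundary condition, and let $H^-$ be obtained by deleting a set $\mathcal R$ of edges. Suppose that a vertex set $\mathcal C$ separates a subgraph $U^+\supset\mathcal R$ from the other edges, and that no vertex of $U^+\setminus\mathcal C$ is wired. Let $\mu^+$ and $\mu^-$ be the measures on $U^+$ and $U^+\setminus\mathcal R$ with $\mathcal C$ wired. Let $E$ be an event of positive probability, determined by the cluster of $\mathcal C$, on which this cluster does not meet $\mathcal R$. Set $s=\mu^-[E]/\mu^+[E]$. Then, on the edges outside $U^+$, the density of the measure of $H^-$ with respect to that of $H^+$ lies in $[1/s,s]$.
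\end{lemma}

\begin{proof}
For a partition $\zeta$ of $\mathcal C$, let $a(\zeta)$ be the probability that all of $\mathcal R$ is closed in $U^+$ with boundary condition $\zeta$. The measure of $H^-$ is that of $H^+$ conditioned on $\mathcal R$ being closed. So the density is proportional to $a(\zeta)$, where $\zeta$ is induced from outside. By monotonicity, $a(\mathrm{wired})\le a(\zeta)\le a(\mathrm{free})$.

On $E$, given the cluster of $\mathcal C$, the remaining edges have free boundary conditions on a subgraph of $U^+$. Thus $\mu^+[\mathcal R\text{ closed}\,|\,E]\ge a(\mathrm{free})$, and
\[
\mu^-[E]=\mu^+[E\,|\,\mathcal R\text{ closed}]\ge\mu^+[E]\,\frac{a(\mathrm{free})}{a(\mathrm{wired})}.
\]
Hence $a(\mathrm{free})/a(\mathrm{wired})\le s$.
\end{proof}

The second lemma says that open paths do not go deep into pockets with small mouths, however many pockets there are.

\begin{lemma}\label{l:pocket}
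Let $V_1,V_2,\dots$ be disjoint parts of a discrete polygon that contain no wired boundary. Suppose that each is cut off by one crosscut, its \emph{mouth}, of diameter at most $\eta\ge\delta$, and that all mouths lie in a fixed bounded set. For $d>0$, the probability that some $V_j$ contains an open path from its mouth to distance $d$ from the mouth is at most $C(d)\,\eta^c$.
\end{lemma}

\begin{proof}
Assume that $\eta\le d/10$, and fix a point $p_j$ in the mouth of $V_j$. Let $F_j$ be the event that $V_j$ contains an open crossing of $A(p_j;d/2,3d/4)$. Given the edges outside $B(p_j,d/2)$, the probability of an open crossing of $A(p_j;\eta,d/2)$ in $V_j$ is at most $C(\eta/d)^c$, by (RSW1). So it suffices to show that $\sum_j\PP[F_j]\le C(d)$.

Fix a finite family of annuli $A=A(z;d/32,d/16)$ whose inner discs cover the $d$-neighborhood of the bounded set. On $F_j$, there is an open crossing of $V_j\cap A$ for one of these annuli that is disjoint from the mouth of $V_j$. For a fixed $A$ and such $j$, let $u_j$ be the probability of this crossing in the model on $V_j\cap A$ with all vertices on $\partial A$ wired together. It bounds the actual probability from above.

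With this wiring, the model on $\bigcup_j(V_j\cap A)$ is a product over $j$, and it is dominated by the wired model on $A$. By (RSW1), $\prod_j(1-u_j)\ge c$. Hence $\sum_ju_j\le\log(1/c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:outer}]
We make a finite sequence of modifications. Each changes the marked domain arbitrarily little in the Carath\'eodory sense, which gives (i). Each lowers the probability of $A$ by an arbitrarily small amount, uniformly in $A$, which gives (ii). Let $z_0=\varphi^{-1}(0)$. Auxiliary Jordan arcs are discretized by uniformly convergent simple lattice paths with the same incidences.

\smallbreak
\emph{Step 1: Moving the wired arcs into the bulk.}
For each $j$, choose a point $\zeta_j$ close to $\xi_j$ on the adjacent free arc of $\partial\U$, and a much smaller half-disc $B_j$ around $\zeta_j$. By (RSW2), the open clusters meeting $\varphi_\delta^{-1}(B_j)$ reach neither $L$ nor a wired arc, except with small probability. Revealing them shows that deleting these half-discs lowers the probability of $A$ only slightly.

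Next, for each $r$, join $\partial B_{2r-1}$ to $\partial B_{2r}$ by a smooth arc in $\U$ that runs close to the $r$-th wired arc. Remove the strip behind it and make it the new wired arc. By comparison of boundary conditions, this increases the probability of $A$.

We obtain discrete polygons $\Omega_1^\delta$ converging to a polygon $\Omega_1\supset L$ with locally connected boundary. Each wired arc of $\Omega_1$, prolonged at both ends by a short piece of the free boundary, is a compact Jordan arc in $\Omega$. We call these prolonged arcs \emph{fixed}. Near them, $\partial\Omega_1^\delta$ is a uniformly convergent simple lattice path, and we use these same paths in all later domains.

\smallbreak
\emph{Step 2: Keeping only a finite graph of the boundary.}
The set $\partial\Omega_1$ is a locally connected continuum. It is therefore arcwise connected, and it contains a Jordan curve separating $z_0$ from $\infty$~\cite{Why}. Start with this curve, the fixed arcs, and a large finite subset of $\partial\Omega_1$. Connect them successively by arcs in $\partial\Omega_1$, each stopped when it first meets another component. The result is a finite connected graph $T\subset\partial\Omega_1$ having the fixed arcs among its edges.

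Let $\Omega_2\supset\Omega_1$ be the component of $\mathbb C\setminus T$ containing $z_0$, with the same wired arcs. As the finite set becomes dense, $\Omega_2$ converges to $\Omega_1$ in the Carath\'eodory sense. Fix $T$ such that it is close.

By the Schoenflies theorem, after subdividing non-fixed edges, some homeomorphism $\psi$ of the plane maps every edge of $T$ to a segment. Fix a small $\varrho>0$. Around each vertex $v$, let $B_v\subset B(v,\varrho/2)$ be the $\psi$-preimage of a small closed disc. Put $G_0=\Omega_2\setminus\bigcup_vB_v$. Its boundary consists of arcs of the curves $\partial B_v$ and of \emph{sides} of edges, and an edge may contribute two sides. All sides, other than those of the fixed arcs facing $\Omega_1$, are called \emph{movable}.

Let $\Sigma$ be the universal cover of $\mathbb C\setminus\bigcup_vB_v$. The simply connected domain $G_0$ lifts to $\Sigma$, where its sides become disjoint crosscuts. For $|t|\le t_0$, with $t_0$ small, define $G_t\subset\Sigma$ by moving each movable side outwards by the signed distance $t$ in $\psi$-coordinates, keeping its ends on the curves $\partial B_v$. Choose $t_0$ so that $L\subset G_{-t_0}$. These domains have two properties.
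\begin{itemize}[leftmargin=*]
\item For $t<0$, the domain $G_t$ projects injectively onto a Jordan polygon. It is close to $\Omega_2$ when $\varrho$ and $|t|$ are small.
\item For each movable side, the strip $U_t$ between the levels $-t_0$ and $t$ projects injectively onto a Jordan domain, also when $t>0$.
\end{itemize}
The lattice lifts to $\Sigma$, so every $G_t$ carries a random-cluster measure $\PP^\delta_{G_t}$ with boundary condition $\beta$.

\smallbreak
\emph{Step 3: Comparing $\Omega_1^\delta$ with $G_t$ for fixed $t>0$.}
Every point of $T$ is a limit of points outside $\Omega_1^\delta$, by Carath\'eodory convergence. We may therefore deform the non-fixed edges by homeomorphisms of the plane that tend uniformly to the identity, so that points outside $\Omega_1^\delta$ cut them into pieces of diameter at most $\eta_\delta\to0$. The deformed edges then meet $\Omega_1^\delta$ in crosscuts of diameter at most $\eta_\delta$. Let $V_j$ be the maximal parts of $\Omega^\delta_1$ that these crosscuts separate from $z_0$. They are disjoint, and for small $\delta$ they avoid $L$ and the wired arcs.

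Fix a small $d>0$. Let $Y$ be the set of lattice vertices that lie within distance $\varrho$ of a vertex of $T$, or lie in some $V_j$ at distance at least $d$ from its mouth. By (RSW1) and Lemma~\ref{l:pocket}, the open clusters meeting $Y$ reach $L$ or a wired arc with probability at most
\begin{equation}\label{e:err}
C(T)\,\varrho^c+C(d)\,\eta_\delta^c .
\end{equation}
Let $\Gamma$ be the component of $\Omega_1^\delta\setminus Y$ that contains $L$ and the wired arcs. Revealing the clusters of $Y$ shows that the probability of $A$ in $\Omega_1^\delta$ exceeds its probability in $\Gamma$, with free boundary along $Y$, by at most~\eqref{e:err}.

We claim that $\Gamma$ lifts to a subgraph of $G_t$. For small $\delta$, each $B_v$ contains an interior point outside the simply connected domain $\Omega_1^\delta$. So every cycle of $\Gamma$ is contractible in $\mathbb C\setminus\bigcup_vB_v$, and $\Gamma$ lifts injectively to $\Sigma$. A path of $\Gamma$ from $z_0$ that does not enter the pockets crosses neither a deformed edge nor a fixed arc. Its lift therefore stays in $G_{t/2}$ for small $\delta$. Inside a pocket, a path of $\Gamma$ stays within distance $d$ of the mouth and at distance at least $\varrho/2$ from all $B_v$. If $d$ is small in terms of $t$, its lift stays in $G_t$. This proves the claim.

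By monotonicity in the graph, the probability of $A$ in $\Omega_1^\delta$ is at most $\PP^\delta_{G_t}[A]$ plus~\eqref{e:err}. The error is small if we choose $\varrho$ small after $T$, and then let $\delta\to0$.

\smallbreak
\emph{Step 4: Comparing $G_t$ with $G_{-t}$.}
We move the finitely many movable sides from level $t$ to level $-t$, one at a time. For one side, apply Lemma~\ref{l:ratio} with $\mathcal C$ the crosscut at level $-t_0$, with $U^+=U_t$, and with $U^+\setminus\mathcal R=U_{-t}$. Let $E$ be the event that the cluster of $\mathcal C$ stays below level $u\in(-t_0,-t_0/2)$. Choose $u$ so that it is not an atom of the maximal level reached by $\SLE_\kappa$ in $U_0$ between the ends of $\mathcal C$.

If $t=t(\delta)\to0$, then the discretizations of $U_t$ and of $U_{-t}$ are both tame approximations of the planar Jordan polygon $U_0$. By Theorem~\ref{t:input}, $\mu^+[E]$ and $\mu^-[E]$ converge to the same limit, which is positive by the support theorem. By a diagonal argument, the ratio $s$ in Lemma~\ref{l:ratio} tends to one as $\delta\to0$ and then $t\to0$. Since $L$ lies outside all of the strips,
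\[
\lim_{t\to0}\limsup_{\delta\to0}\ \sup_A\big|\PP^\delta_{G_t}[A]-\PP^\delta_{G_{-t}}[A]\big|=0 .
\]

To conclude, choose in order the half-discs and strips of Step~1, then $T$, $\varrho$, $t_0$, $t$, and $d$, and finally take $\delta$ small. The Jordan polygon $\hat\Omega=G_{-t}$ has the required properties.
\end{proof}

\end{document}
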